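\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\swapnumbers
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{icorollary}[itheorem]{Corollary}
\newtheorem{iproposition}[itheorem]{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}
\newcommand{\npar}[1]{\par\medskip\refstepcounter{theorem}%
\noindent\textbf{\thetheorem. #1}\ }
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
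\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Sec}{Sec}

\title[Symmetric spaces of tube type]{Numerical characterisation of
Hermitian symmetric spaces of tube type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Fano manifold of Picard number one whose minimal rational
curves have anticanonical degree $d$ and secant defect $\delta>0$. We prove
that two general points are joined by a chain of at most $1+(d-2)/\delta$ of
these curves. If this bound is attained and is at least three, then $X$ is a
Hermitian symmetric space of tube type. The variety of minimal rational
tangents is allowed to be singular.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a Fano manifold of dimension $n$ and Picard number one. Let $\cK$
be a family of minimal rational curves on $X$, and let $d$ be their
anticanonical degree. The chains of $m$ free members of $\cK$ starting at a
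general point cover a set of some dimension $d_m$, and by \cite{Nad91} one has
\[
d-1=d_1<d_2<\dots<d_r=n
\]
for an integer $r$ called the \emph{length} of $X$. We call
\[
\delta:=2d_1-d_2\ \geq\ 2d-2-n
\]
the \emph{secant defect} of $\cK$. Length one characterises the projective
space \cite{CMS02}. The problem of computing the $d_m$ and $r$ in general was
put forward by Hwang and Kebekus, who related these numbers to the secant
varieties of the variety of minimal rational tangents (VMRT)
$\cC_x\subset\PP(T_{X,x})$ at a general point $x$. Zak's theorem on linear
normality then gives the following.

\begin{itheorem}[{\cite[Cor.3.16]{HK05}, \cite[Prop.2.5]{IR10}}]
\label{t:lines}
Suppose that the members of $\cK$ are lines in some projective embedding of
$X$. If $d>\frac23 n$, then $r\leq 2$.
\end{itheorem}

In the same setting Watanabe \cite{Wat11} studied the boundary case
$d=\frac23 n$ by means of the classification of Severi varieties. The
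assumption on lines is there to make $\cC_x$ smooth, since Zak's theorems
\cite{Zak93} are false for singular varieties. Their extension by Chiantini
and Ciliberto \cite{CC10} still requires a regularity condition along the
contact loci. However, Hwang and Kim \cite{HKim15} showed that $\cC_x$ can be
singular, even for $d=n-1$.

We show here that the bound predicted by Zak's theory of higher secant
varieties holds for every family of minimal rational curves, and we determine
the extremal manifolds.

\begin{itheorem}\label{t:main}
Let $X$ be a Fano manifold of Picard number one, and let $\cK$ be a family of
minimal rational curves with secant defect $\delta>0$.
\begin{enumerate}
\item The VMRT at a general point is irreducible and linearly nondegenerate.
\item One has $(r-1)\,\delta\leq d-2$.
\item If equality holds and $r\geq3$, then $X$ is the Lagrangian Grassmannian
$LG(r,2r)$, the Grassmannian $G(r,2r)$, the spinor variety $OG(2r,4r)$, or
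the Freudenthal variety $E_7/P_7$ (with $r=3$).
\end{enumerate}
\end{itheorem}

The manifolds in (c) are the irreducible compact Hermitian symmetric spaces
of tube type and rank $r\geq 3$, and they all attain the bound. Statement (a)
applies in particular whenever $2d\geq n+3$. In this range it answers Hwang's
question on the irreducibility of the VMRT \cite[\S5, Question 2]{Hwa01}, and
it removes the smoothness assumption from the nondegeneracy theorem of Hwang
and Mok \cite[Thm.2.5]{Hwa01}. We also obtain statements which involve only
$n$ and $d$.

\begin{icorollary}\label{c:main}
Let $X$ be a Fano manifold of dimension $n$ and Picard number one, with a
family of minimal rational curves of anticanonical degree $d$.
\begin{enumerate}
\item If $d>\frac23n$, then $r\leq2$.
\item If $d=\frac23n$ and $n>3$, then $r\leq 2$ unless $X$ is one of
$LG(3,6)$, $G(3,6)$, $OG(6,12)$, $E_7/P_7$.
\item If $d>\frac12n$, then $r\leq3$.
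\end{enumerate}
\end{icorollary}

\subsection*{Outline of the proof}

Fix the two end points $x,y$ of a general chain $l\cup l'$ of two minimal
curves, and let the node $z$ move. The resulting chains form a projective
manifold $\Delta$ of dimension $\delta$, on which the tangent lines $T_zl$ and
$T_zl'$ are ample line bundles. This positivity takes the place of the
smoothness of $\cC_x$. We use it through holomorphic $1$-forms defined along
$l$: evaluating them at the node gives sections of negative line bundles,
which have to vanish. The outcome is a statement on the contact loci of the
VMRT.

\begin{iproposition}\label{p:contact}
In the situation of Theorem~\ref{t:main}, suppose that $r\geq2$. Let $k+1$ be
the least number of general tangent spaces of $\cC_x$ which span
$\PP(T_{X,x})$, and let $\gamma_j$ be the dimension of the contact locus of
the span of $j+1$ general tangent spaces (see \S\ref{s:secant}). Then
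\[
\gamma_j\geq\gamma_{j-1}+\delta\qquad\text{for }1\leq j\leq k.
\]
If $k\geq2$ and $\gamma_1=\delta$, the contact locus for two general points
is a smooth quadric containing both of them.
\end{iproposition}

The inequality in Theorem~\ref{t:main} follows at once. In the extremal case
the quadrics determine the second fundamental form of $\cC_x$ by Hurwitz'
theorem on composition algebras. Theorems of Bompiani and Landsberg then
identify $\cC_x$, and a theorem of Mok identifies $X$.

We will need to smooth pairs of minimal curves while keeping two points
fixed. This technique was used by Miyaoka \cite{Miy04} and by Dedieu and
H\"oring \cite{DH17} to characterise quadrics, and by de Jong and Starr
\cite{dJS06} for complete intersections. Bounding $k$ by a superadditivity
statement is Zak's idea \cite[Ch.V]{Zak93}.

\section{Notation and conventions}

All varieties are complex, and $\PP(T)$ is the space of lines in the vector
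space $T$. We refer to \cite[Ch.II]{Kol96} and \cite{Hwa01} for the
deformation theory of rational curves, and to \cite{FP97} for stable maps. A
rational curve $l$ is regarded as a morphism $\PP^1\to X$. We write $T_X|_l$
for the pull-back of $T_X$, and use the same letter for a point of $l$ and
for its image. If $l$ is free, $T_l^+\subset T_X|_l$ is the sum of the
summands of positive degree.

\npar{Minimal rational curves.}\label{s:minimal}
A \emph{family of minimal rational curves} is an irreducible component of
$\mathrm{RatCurves}^n(X)$ whose members through a general point form a
non-empty proper variety. These members are free, and from now on $\cK$
denotes the open set of free curves in the family. The evaluation map
$e\colon\cU\to X$ of the universal family over $\cK$ is smooth. For general
$x$, the fibre $\cK_x:=e^{-1}(x)$ is smooth and projective of pure dimension
$p:=d-2$.

The curves in $\cK_x$ are immersed at their marked point, and the tangent map
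$\tau_x\colon\cK_x\to\PP(T_{X,x})$ is finite \cite[Thm.3.3, Thm.3.4]{Keb02}.
It is birational onto its image $\cC_x$ \cite[Thm.1]{HM04}. For general
$l\in\cK_x$, the affine tangent space to $\cC_x$ at $\tau_x(l)$ is
$T^+_{l,x}$.

\npar{Chains.}
A \emph{chain} is a nodal string $C=l_1\cup\dots\cup l_m$ of $m\geq 1$ free
rational curves, with two distinct smooth marked points $x\in l_1$ and
$y\in l_m$. We set
\[
N(C):=H^0(C,\Omega_X|_C).
\]
As the components are free, a non-zero element of $N(C)$ vanishes nowhere.
Hence $N(C)$ maps isomorphically onto a subspace
$N(C)_x\subset\Omega_{X,x}$. For a single curve one has
$N(l)_x=(T^+_{l,x})^\perp$.

\begin{lemma}\label{l:tangent}
The values at $x$ of the sections of $T_X|_C$ which vanish at $y$ form the
annihilator of $N(C)_x$.
\end{lemma}

\begin{proof}
For $m=1$ both spaces are $T^+_{l_1,x}$. For $m>1$ let $z$ be the node on
$l_1$, and let $C'=l_2\cup\dots\cup l_m$. By induction, we are looking at the
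values at $x$ of the sections $s$ of $T_X|_{l_1}$ with $s(z)\perp N(C')_z$.
These values include $T^+_{l_1,x}$, so a covector annihilating them extends
to some $\xi\in N(l_1)$. The function $\xi(s)$ is constant on $l_1$, so the
remaining condition is $\xi_z\in N(C')_z$.
\end{proof}

We will use the following two results, in which $X$ and $\cK$ are as in the
introduction and $x$ is general. The first is stated using Terracini's lemma.

\begin{theorem}[{\cite[Thm.3.12]{HK05}}]\label{t:HK}
If $\cK_x$ is irreducible and $k+1$ general tangent spaces of $\cC_x$ span
$\PP(T_{X,x})$, then $r\leq k+1$.
\end{theorem}

\begin{theorem}[{\cite{Mok08}, see also \cite[Thm.4.9]{Hwa14}}]\label{t:Mok}
If $\cC_x\subset\PP(T_{X,x})$ is projectively equivalent to the VMRT of an
irreducible compact Hermitian symmetric space $S$, then $X\simeq S$.
\end{theorem}

\section{Preliminaries on secant varieties}

This section is about projective geometry only. Its purpose is to recognise
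the VMRTs of the manifolds in Theorem~\ref{t:main}(c) without knowing
beforehand that they are smooth. For smooth varieties
Proposition~\ref{p:scorza} is part of Zak's classification of Scorza
varieties \cite[Ch.VI]{Zak93}; see also \cite{Cha03}. The approach to such
questions through the second fundamental form is due to Landsberg
\cite{Lan96}.

\npar{Contact loci.}\label{s:secant}
Let $\cC\subsetneq\PP(T)$ be an irreducible nondegenerate variety of
dimension $p$. For a smooth point $u$, let $T_u\subset T$ be the affine
tangent space. We also write $u$ for a vector representing this point. Let
$u_0,u_1,\dots$ be general points, and set
\[
T_i:=T_{u_i},\qquad S_j:=T_0+\dots+T_j,\qquad \delta:=\dim (T_0\cap T_1).
\]
Let $k\geq1$ be the least integer with $S_k=T$. Since $\cC$ is nondegenerate,
\begin{equation}\label{e:notin}
u_j\notin S_{j-1}\qquad\text{for }1\leq j\leq k.
\end{equation}
The \emph{contact locus} $\Gamma_j=\Gamma(u_0,\dots,u_j)$ is the closure of
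the irreducible component through $u_0$ of the set of smooth points $u$ with
$T_u\subset S_j$. We set $\gamma_j:=\dim\Gamma_j$. The next lemma is well
known.

\begin{lemma}\label{l:contact}
\begin{enumerate}
\item The variety $\Gamma_j$ is well defined and smooth at $u_0$, and
$\Gamma_0\subset\dots\subset\Gamma_k=\cC$.
\item For $1\leq j\leq k$ one has $\dim S_j-\dim S_{j-1}\geq p+1-\gamma_j$.
\item Suppose that $k\geq2$. The closure of the set of smooth points of the
secant variety $\Sec\cC$ with affine tangent space $S_1$ is a linear space
$\Pi$ of dimension $2\gamma_1+1-\delta$ containing $\Gamma_1$ and $u_1$. The
line $\langle u_0,u_1\rangle$ meets $\cC$ in a scheme of length two.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $u_0$, the condition $T_u\subset S_j$ defines the fibre of the map
$u\mapsto T_u+T_1+\dots+T_j$. Generic smoothness gives (a). The fibre through
$u_0$ of the projection of $\cC$ from $T_1+\dots+T_j$ has dimension
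$\dim T_0\cap(T_1+\dots+T_j)$, and near $u_0$ it lies in $\Gamma_j$. This
gives (b). The first assertion of (c) is \cite[Prop.3.9]{CC10}. The second is
the trisecant lemma, since $S_1\neq T$ implies that $\cC$ has codimension at
least two.
\end{proof}

We need two rigidity theorems. Neither assumes smoothness.

\begin{theorem}\label{t:rigid}
Let $\cC$ be an irreducible nondegenerate projective variety.
\begin{enumerate}
\item \textup{(Bompiani, see \cite[Thm.2.2]{PR13})} Suppose that $\cC$ has
dimension $k$, that it spans a projective space of dimension
$\binom{k+2}2-1$, and that two general points lie on an irreducible conic in
$\cC$. Then $\cC$ is the Veronese variety $v_2(\PP^k)$.
\item \textup{(\cite{Lan99})} Let $Z$ be a Segre variety
$\PP^a\times\PP^b$ with $a,b\geq2$, a Grassmannian $G(2,m)$ with $m\geq6$, or
the Cayley plane. If the second fundamental form of $\cC$ at a general point
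is isomorphic to that of $Z$, then $\cC$ is projectively equivalent to $Z$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{p:scorza}
In the situation of \S\ref{s:secant}, suppose that $\delta>0$, $k\geq2$ and
$\gamma_j=j\delta$ for $1\leq j\leq k$. Suppose also that $\Gamma_1$ is a
smooth quadric containing $u_1$. Then $\cC$ is projectively equivalent to
$v_2(\PP^k)$, to $\PP^k\times\PP^k$, to $G(2,2k+2)$, or to the Cayley plane
(with $k=2$).
\end{proposition}

\begin{proof}
We have $p=\gamma_k=k\delta$. Set $V:=T_0/\C u_0$ and $E:=T/T_0$, and write
$\bar u\in E$ for the class of $u$. By Lemma~\ref{l:contact}(b),
\begin{equation}\label{e:dimE}
\dim E\geq k+\tbinom k2\delta.
\end{equation}
Let $\II\colon V\times V\to E$ be the second fundamental form at $u_0$, and
write $\II(v)$ for $\II(v,v)$. For general $u$, let $A_u\subset V$ be the
tangent space at $u_0$ of the quadric $\Gamma(u_0,u)$. This quadric is smooth
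and $u\notin T_0$, so
\begin{equation}\label{e:rankone}
\II|_{A_u}=q_u\cdot\bar u
\end{equation}
with $q_u$ a nondegenerate quadratic form. In particular the image of $\II$
spans $E$, and a non-isotropic vector of $A_u$ determines the line
$\C\bar u$. These lines form a variety of dimension $p-\delta$, so the union
of the $A_u$ is dense in $V$. We write $A_i,q_i$ for $A_{u_i},q_{u_i}$.

\medskip\noindent
\emph{Step 1. For $1\leq j\leq k$, the tangent space to $\Gamma_j$ at $u_0$
is $A_1\oplus\dots\oplus A_j$.}
It contains $A_1,\dots,A_j$ and has dimension $j\delta$. Let $v\in A_j$ be
tangent to $\Gamma_{j-1}$. Differentiating the inclusion
$T_u\subset S_{j-1}$ along $v$ gives $\II(v,V)\subset S_{j-1}/T_0$. By
\eqref{e:notin} and \eqref{e:rankone}, the vector $v$ lies in the kernel of
$q_j$, so it is zero. The claim follows by induction.

\medskip\noindent
\emph{Step 2. The composition algebra.}
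Let $P_{ij}\subset T$ be the vector space of dimension $\delta+2$ spanned by
$\Gamma(u_i,u_j)$. We first check that $P_{12}\cap T_0=0$. The tangent
hyperplanes of $\Gamma(u_0,u_1)$ at $u_0$ and $u_1$ meet in a vector space of
dimension $\delta$, so $T_0\cap T_1\subset P_{01}$. We have
$P_{12}=(P_{12}\cap T_1)\oplus\C u_2$ and $u_2\notin S_1$. Hence
$P_{12}\cap T_0$ lies in $T_1$, and therefore in
$P_{12}\cap P_{01}\cap T_1$. This last space is $\C u_1$, by Step~1 applied
at the point $u_1$. Since $u_1\notin T_0$ we get $P_{12}\cap T_0=0$, and we
can view $P_{12}$ as a subspace of $E$.

For general $w\in\Gamma(u_1,u_2)$ we have $T_w\subset T_1+T_2$. Thus
$\Gamma(u_0,w)\subset\Gamma_2$ and $A_w\subset A_1\oplus A_2$. The lines
$\C\bar w$ are pairwise distinct, so the union of these $A_w$ is dense in
$A_1\oplus A_2$. Let $q$ be the quadratic form on $P_{12}$ which defines
$\Gamma(u_1,u_2)$, and let $\mu_{12}:=\II|_{A_1\times A_2}$. It follows that
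$\mu_{12}$ has values in $P_{12}$, and that
\[
q\bigl(q_1(a)\bar u_1+2\mu_{12}(a,b)+q_2(b)\bar u_2\bigr)=0
\qquad\text{for all }a\in A_1,\ b\in A_2 .
\]
The terms of bidegree $(3,1)$ and $(1,3)$ show that $\mu_{12}$ has values in
$E_{12}:=\langle \bar u_1,\bar u_2\rangle^\perp\subset P_{12}$. The line
$\langle u_1,u_2\rangle$ is not contained in $\cC$, so
$q(\bar u_1,\bar u_2)\neq0$, and $E_{12}$ is nondegenerate of dimension
$\delta$. After rescaling $q$, the term of bidegree $(2,2)$ reads
\[
q(\mu_{12}(a,b))=q_1(a)\,q_2(b).
\]
By Hurwitz' theorem $\delta\in\{1,2,4,8\}$, and we can identify $A_1$, $A_2$
and $E_{12}$ isometrically with the complex composition algebra $\A$ of
dimension $\delta$ so that $\mu_{12}(a,b)=ab^*$. Here $b^*$ is the conjugate
of $b$. The same holds for every pair $i<j$. Since the image of $\II$ spans
$E$, the bound \eqref{e:dimE} gives
\begin{equation}\label{e:sum}
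E=\bigoplus_{i}\C\bar u_i\oplus\bigoplus_{i<j}E_{ij}.
\end{equation}

If $\delta=1$, then $\dim T=\binom{k+2}2$ and Theorem~\ref{t:rigid}(a)
applies. If $\delta>1$ and $k=2$, then $\II(a+b)=(aa^*,2ab^*,bb^*)$. This is
the second fundamental form of $\PP^2\times\PP^2$, of $G(2,6)$ or of the
Cayley plane, and Theorem~\ref{t:rigid}(b) applies.

\medskip\noindent
\emph{Step 3. The case $\delta>1$, $k\geq3$.}
We show that $\A$ is associative, in analogy with Desargues' theorem. Call a
vector of norm one a unit vector, and fix a unit vector $a_0\in A_1$. For
$a\in A_1$ and $j\geq2$, let $g_j(a)$ be the endomorphism of $A_j$ obtained
by composing $\mu_{1j}(a_0,\cdot)$ with the adjoint of $\mu_{1j}(a,\cdot)$.
It is linear in $a$. If $a$ is a unit vector, it is the isometry
characterised by
\[
\mu_{1j}(a,g_j(a)b)=\mu_{1j}(a_0,b)\qquad\text{for all } b\in A_j.
\]

For general $u$, the space $A_u$ is the graph of a linear map
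$f=(f_2,\dots,f_k)$ from $A_1$ to $A_2\oplus\dots\oplus A_k$. The
$\bar u_1$-component of $\II(a+f(a))$ in \eqref{e:sum} is $q_1(a)$. By
\eqref{e:rankone}, the vector $\II(a+f(a))$ is therefore the same for all
unit vectors $a$. Its component in $E_{1j}$ gives $f_j(a)=g_j(a)f_j(a_0)$.
Thus $A_u$ is determined by $f(a_0)$. As the union of the $A_u$ is dense in
$V$, the vectors $f(a_0)$ are dense in $A_2\oplus\dots\oplus A_k$. We obtain
\begin{equation}\label{e:invariant}
\II\Bigl(a+\sum_{j\geq2}g_j(a)b_j\Bigr)=\II\Bigl(a_0+\sum_{j\geq2}b_j\Bigr)
\end{equation}
for every unit vector $a\in A_1$ and all $b_j\in A_j$.

Let $G$ be the group of tuples $(g_2,\dots,g_k)$ of isometries of
$A_2,\dots,A_k$ which preserve the $\mu_{ij}$ with $2\leq i<j$. Such a tuple
is determined by $g_2$. Identify $\mu_{23}$ with the map $(b,c)\mapsto bc^*$
on $\A$, and set $t:=g_2(1)$. Taking $c=1$ and then $b=1$ in
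$g_2(b)g_3(c)^*=bc^*$ gives $g_2(b)=bt$ and $g_3(c)=ct$. Hence
$(bt)(t^*c^*)=bc^*$ for all $b,c$, or equivalently
\[
(bt)c=b(tc)\qquad\text{for all }b,c\in\A .
\]
By \eqref{e:invariant}, the tuple $(g_j(a))_j$ lies in $G$ for every unit
vector $a$. The map $a\mapsto g_2(a)1$ is a linear isometry $A_1\to\A$
sending $a_0$ to $1$, and we use it to identify $A_1$ with $\A$. So every
unit vector $t$ occurs. Since these span $\A$, the algebra is associative and
$\delta\in\{2,4\}$.

As elements of $G$ are determined by $g_2$, we have
$g_j(t')g_j(t)=g_j(tt')$. Thus $b\cdot t:=g_j(t)b$ makes $A_j$ a right
$\A$-module. It is free of rank one, because $t\mapsto b\cdot t$ is an
isometry when $b$ is a unit vector. Hence $V\simeq\A^k$, and
\eqref{e:invariant} shows that $\II$ is invariant under right multiplication
by unit vectors.

If $\delta=2$, this is the action of $\C^*$ on $\C^k\oplus\C^k$ with weights
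$1$ and $-1$, and the invariant quadratic forms are spanned by the $k^2$
products of two coordinates of opposite weights. If $\delta=4$, it is the
action of $SL_2$ on $\C^{2k}\otimes\C^2$, and they are spanned by the
$\binom{2k}2$ minors. In both cases their number is $\dim E$. So $\II$ is the
second fundamental form of $\PP^k\times\PP^k$ or of $G(2,2k+2)$, and
Theorem~\ref{t:rigid}(b) finishes the proof.
\end{proof}

\section{The main construction}

\npar{Set-up.}\label{s:setup}
Throughout this section $X$ and $\cK$ are as in Theorem~\ref{t:main}, and
$r\geq2$. Let $\cD$ be the space of chains $C=l\cup l'$ of two members of
$\cK$, with marked points $x\in l$, $y\in l'$ and node $z$. It is smooth of
pure dimension $n+2(d-1)$, and the three maps $\cD\to X$ given by $x$, $y$
and $z$ are smooth.

Let $\cD'$ be a component of $\cD$, and let $Z\subset X\times X$ be the
closure of its image under $(x,y)$. By Lemma~\ref{l:tangent}, the general
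fibre of $\cD'\to Z$ has dimension
\begin{equation}\label{e:delta}
\delta(\cD')=\dim\,(T^+_{l,z}\cap T^+_{l',z}),
\end{equation}
where $C\in\cD'$ is general. The secant defect $\delta$ is the least of these
numbers, so they are all positive. We call $\cD'$ \emph{good} if
$\delta(\cD')<d-1$.

\npar{Chains with fixed end points.}\label{s:Delta}
Let $\cD'$ be good, let $(x,y)\in Z$ be general, and let $\Delta$ be a
connected component of the fibre of $\cD'$ over $(x,y)$. Each of $x$ and $y$
is a general point of $X$. Since $\dim Z>n+d-1$, no member of $\cK$ passes
through both. The fibre of $\cD$ over $(x,y)$ is therefore the whole fibre
product over $X$ of the universal families over $\cK_x$ and $\cK_y$. So
$\Delta$ is projective. By generic smoothness $\cD'\to Z$ is a submersion
along $\Delta$. Hence $\Delta$ is smooth, and Lemma~\ref{l:tangent} gives
\begin{equation}\label{e:constant}
N(C)_x^\perp=\{v\in T_{X,x}\mid (v,0)\in T_{Z,(x,y)}\}
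\qquad\text{for every }C\in\Delta.
\end{equation}
In particular $N(C)_x$ does not depend on $C\in\Delta$.

Let $L$ and $L'$ be the line bundles on $\cD$ with fibres $T_zl$ and $T_zl'$.
Let $\tau\colon\Delta\to\cC_x$ be the map $C\mapsto\tau_x(l)$.

\begin{lemma}\label{l:ample}
On $\Delta$ one has $L\simeq\tau^*\cO(1)$ and $L\equiv L'$, and these line
bundles are ample.
\end{lemma}

\begin{proof}
The curves $l$ form a $\PP^1$-bundle over $\Delta$ with disjoint sections
$\sigma_x$ and $\sigma_z$. Their normal bundles $\tau^*\cO(-1)$ and $L$ are
dual to each other. The pull-back of $-K_X$ has degree $d$ on the fibres and
is trivial on $\sigma_x$, so it is equivalent to $d\sigma_z$. Hence
$dL\equiv z^*(-K_X)$, and in the same way $dL'\equiv z^*(-K_X)$.

Suppose that $z\colon\Delta\to X$ contracts a curve. Then $L$ and $L'$ have
degree zero on it. As $\tau_x$ and $\tau_y$ are finite, the pointed curves
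$(l,x)$ and $(l',y)$ are constant along it. This leaves finitely many choices
for the node, a contradiction. So $z$ is finite and $L$ is ample.
\end{proof}

The following lemma is our substitute for Zak's theorem on tangencies.

\begin{lemma}\label{l:vanishing}
Let $B\subset\Delta$ be an irreducible projective curve. Let
$\xi\in\Omega_{X,x}$ be a covector which lies in $N(l)_x$ for general
$l\cup l'\in B$. Then for every $l\cup l'\in B$ it extends to an element of
$N(l)$, and this extension vanishes on $T_zl'$.
\end{lemma}

\begin{proof}
Let $S$ be the ruled surface formed by the curves $l$ over the normalisation
of $B$. The extensions of $\xi$ define a rational section of $\Omega_X|_S$
whose poles lie along fibres. Suppose that it has a pole along a fibre $l$.
Its leading coefficient is then a non-zero element of $N(l)$. This element
vanishes at $x$, because the section is constant along $\sigma_x$. That is
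impossible, so the section is regular. Evaluating it on $T_zl'$ gives a
section of the dual of $L'$, which is zero by Lemma~\ref{l:ample}.
\end{proof}

\npar{Smoothing the chains.}\label{s:smoothing}
Let $\cM$ be the space of two-pointed stable maps of genus zero which have no
automorphisms, and whose components are free or contracted. It is smooth. It
contains $\cD$ as a locally closed divisor with normal bundle $L\otimes L'$.
Let $\cM'$ be the component of $\cM$ containing a good component $\cD'$.

\begin{lemma}\label{l:sameimage}
The evaluation map $\cM'\to X\times X$ has its image in $Z$.
\end{lemma}

\begin{proof}
Otherwise there is a function, on an affine open set meeting $Z$, which
vanishes on $Z$ but not on the image of $\cM'$. Its pull-back vanishes to
some finite order $m\geq1$ along $\cD'$. The leading term restricts to a
non-zero section of $(L\otimes L')^{-m}$ on a general $\Delta$. This
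contradicts Lemma~\ref{l:ample}, since $\dim\Delta>0$.
\end{proof}

Thus $\Delta$ is a divisor in a connected component $W$ of a general fibre of
$\cM'\to Z$. The variety $W$ is smooth, and
\begin{equation}\label{e:normal}
N_{\Delta/W}\simeq L\otimes L'\equiv 2L.
\end{equation}
By generic smoothness and Lemma~\ref{l:tangent}, formula \eqref{e:constant}
also holds for the irreducible curves $C\in W$.

\begin{lemma}\label{l:irreducible}
For general $x$, the variety $\cK_x$ is irreducible.
\end{lemma}

\begin{proof}
Let $\tilde X\to X$ be the normalisation of $X$ in the function field of
$\cU$, and let $\tilde e\colon\cU\to\tilde X$ be the induced map. The points
of $\tilde X$ over a general $z\in X$ correspond to the components of
$\cK_z$. Suppose that $l$ and $l'$ are general in two different components.
The tangent map is birational, so $T^+_{l,z}\neq T^+_{l',z}$. The chains
$l\cup l'$ and $l'\cup l$ therefore lie in good components $\cD_1$ and
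$\cD_2$. Let $S\subset\cM$ be the set of all two-pointed stable maps which
stabilise to $l\cup l'$ when the markings are forgotten. It is connected, so
$\cD_1$ and $\cD_2$ lie in the same component $\cM'$.

Let $\overline\cM$ be the normalisation of the closure of $\cM'$ in the
moduli space of stable maps, and let $\overline\cM\to Y\to Z$ be the Stein
factorisation. A general fibre of $\overline\cM\to Y$ is an irreducible
projective variety of dimension at least two. By Lemma~\ref{l:sameimage} it
meets both $\cD_1$ and $\cD_2$. By \eqref{e:normal}, its intersection with
$\cD_1\cup\cD_2$ is a disjoint union of Cartier divisors with ample normal
bundle. The Hodge index theorem allows only one such divisor. Hence
$\cD_1=\cD_2$, and $\cD_1\to Y$ has connected general fibres.

Consider the map $\cD_1\to\tilde X$ which applies $\tilde e$ to the first
curve and its marked point. It is constant on the general fibres over $Y$, so
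it induces a rational map $Y\dashrightarrow\tilde X$ over $X$. This is a
morphism, since $Y$ is normal and $\tilde X\to X$ is finite. Composing with
$S\to Y$ gives a map $S\to\tilde X$ over $X$. It is constant on the connected
fibres of the map $S\to l\cup l'$ given by the first marking. So it descends
to a continuous map $l\cup l'\to\tilde X$, which agrees with $\tilde e$ on
$l\setminus\{z\}$ and on $l'\setminus\{z\}$. We get
$\tilde e(l,z)=\tilde e(l',z)$, contrary to the choice of $l$ and $l'$.
\end{proof}

It follows that $\cD$ is irreducible. It is good, because $d_2>d_1$. By
\eqref{e:delta}, two general affine tangent spaces of $\cC_x$ meet in
dimension $\delta$.

\npar{Moving the node.}
Let $l\in\cK$ be general. Let $P_l$ be the manifold of triples $(z,l',v)$,
where $z\in l$, $l'\in e^{-1}(z)$, and $v$ is a tangent vector of $l'$ at its
marked point. It is smooth over $l$, and irreducible by
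Lemma~\ref{l:irreducible}. Define
\[
\varphi\colon P_l\to N(l)^*,\qquad \varphi(z,l',v)(\xi)=\xi_z(v),
\]
and let $R_l$ be the closure of its image. On the fibre over a general point
$z$, the map $\varphi$ is the projection of the cone over $\cC_z$ from its
tangent space $T^+_{l,z}$. We show that the image of this projection does not
depend on $z$.

\begin{lemma}\label{l:parallel}
For general $z\in l$, the fibre of $P_l$ over $z$ dominates $R_l$. The
conormal space to $R_l$ at a general point $\varphi(z,l',v)$ is
$N(l\cup l')\subset N(l)$.
\end{lemma}

\begin{proof}
Take any chain $C=l\cup l'\in\cD$ and any $\xi\in N(C)$. We consider the
differential of the function $\xi\circ\varphi$ at $(z,l',v)$. A deformation
of $l'$ fixing $z$ is a section of $T_X|_{l'}$ vanishing at $z$, hence a
section of $T^+_{l'}$. So it moves $v$ inside $T^+_{l',z}$, on which $\xi$
vanishes. The differential therefore factors through $T_zl$. It is linear in
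$v$, and defines an element $\beta(C,\xi)$ of $(T_zl\otimes T_zl')^*$.

Now let $C$ vary in $\Delta$. By \eqref{e:constant} the spaces $N(C)$ form a
trivial vector bundle, and we keep $\xi_x$ fixed. Then $\beta$ is a section
of $(L\otimes L')^{-1}$, so it vanishes by Lemma~\ref{l:ample}.

At a general point of $P_l$, the image of $d\varphi$ is thus annihilated by
$N(C)$. On the other hand, the tangent space to the fibre over $z$ maps onto
$(T^+_{l,z}+T^+_{l',z})/T^+_{l,z}$, which is the whole annihilator of $N(C)$.
So $\varphi$ has the same rank as its restriction to the fibre, and both
claims follow.
\end{proof}

\begin{lemma}\label{l:nondegenerate}
For general $x$, the variety $\cC_x$ spans $\PP(T_{X,x})$.
\end{lemma}

\begin{proof}
Let $\mathcal F\subset\Omega_X$ be the saturated subsheaf whose fibre at a
general point $z$ is the annihilator of $\cC_z$. A general $l$ lies in the
locus where $\mathcal F$ is a subbundle. By Lemma~\ref{l:parallel}, the
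bundle $\mathcal F|_l$ is the trivial subbundle generated by the elements of
$N(l)$ which vanish on $R_l$. Since $\operatorname{Pic}X\simeq\mathbb Z$, we
get $\det\mathcal F\simeq\cO_X$. A Fano manifold has no non-zero holomorphic
forms of positive degree, so $\mathcal F=0$.
\end{proof}

The notation of \S\ref{s:secant} now applies to
$\cC=\cC_x\subsetneq\PP(T_{X,x})$, with the same number $\delta$.

\begin{lemma}\label{l:transfer}
Let $u_0,u_1\in\cC_x$ be general. There is a chain $C=l\cup l'$ starting at
$x$, which can be taken general in $\cD$, such that:
\begin{enumerate}
\item $\tau_x(l)=u_0$ and $N(C)_x=(T_0+T_1)^\perp$;
\item an element $\xi\in N(l)$ vanishes on $T_zl'$ if and only if
$\xi_x(u_1)=0$;
\item the manifold $\Delta$ containing $C$ satisfies
$\tau(\Delta)\subset\Gamma(u_0,u_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $l$ be the curve tangent to $u_0$. By Lemma~\ref{l:parallel} applied to
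$x\in l$, the class of $u_1$ in $T_{X,x}/T_0=N(l)^*$ is a general point of
$R_l$, and the conormal space there is $(T_0+T_1)^\perp$. By the same lemma
this point equals $\varphi(z,l',v)$ for a general element of $P_l$. Choosing
$y\in l'$ general gives (a) and (b). By \eqref{e:constant}, the first curve
$l_1$ of any chain in $\Delta$ satisfies $T^+_{l_1,x}\subset T_0+T_1$. Since
$\Delta$ is irreducible, this gives (c).
\end{proof}

\npar{Proof of Proposition~\ref{p:contact}.}
\emph{Step 1. The inequality.}
Let $1\leq j\leq k$, and apply Lemma~\ref{l:transfer} to the pair
$(u_0,u_j)$. We get a map $\tau\colon\Delta\to\Gamma_j$ with $\tau(C)=u_0$.
Both $\Gamma_{j-1}$ and $\Gamma_j$ are smooth at $u_0$, so
$\tau^{-1}(\Gamma_{j-1})$ has codimension at most $\gamma_j-\gamma_{j-1}$ at
$C$. Suppose that this number is less than $\delta$. Then
$\tau^{-1}(\Gamma_{j-1})$ contains an irreducible projective curve $B$
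through $C$.

By \eqref{e:notin} there is a covector $\xi\perp S_{j-1}$ with
$\xi(u_j)\neq0$. It annihilates $T_u$ for the points $u\in\Gamma_{j-1}$ near
$u_0$, so it satisfies the assumption of Lemma~\ref{l:vanishing}. Its
extension along $l$ therefore vanishes on $T_zl'$. This contradicts
Lemma~\ref{l:transfer}(b).

\medskip\noindent
\emph{Step 2. Tangent directions of the smoothings.}
Suppose from now on that $k\geq2$ and $\gamma_1=\delta$. Apply
Lemma~\ref{l:transfer} to $(u_0,u_1)$, and let $W\supset\Delta$ be as in
\eqref{e:normal}. Taking the tangent direction at $x$ extends $\tau$ to a
morphism
\[
\tau\colon W^\circ\to\PP(T_{X,x})
\]
on a Zariski open neighbourhood of $\Delta$ in $W$. We claim that its image
lies in the linear space $\Pi$ of Lemma~\ref{l:contact}(c), but not in
$\cC_x$.

Keep $x$ fixed and let the general chain $C$ vary. The images of the
corresponding varieties $W^\circ$ sweep out a dense subset of an irreducible
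variety $\Sigma\subset\PP(T_{X,x})$. Let $C'\in W$ be general. The affine
tangent space to $\Sigma$ at $\tau(C')$ consists of the derivatives at $x$ of
the sections of $T_X|_{C'}$ vanishing at $x$. Hence it is
\[
T^+_{C',x}=N(C')_x^\perp=N(C)_x^\perp=T_0+T_1 .
\]
By Terracini's lemma, $\Sigma$ and $\Sec\cC_x$ have the same general tangent
spaces. So they have the same dual variety, and they are equal by biduality.
Thus $\tau(C')$ is a general point of $\Sec\cC_x$ with affine tangent space
$T_0+T_1$, which proves the claim.

\medskip\noindent
\emph{Step 3. The contact locus is a smooth quadric.}
By Lemma~\ref{l:contact}(c), the space $\Pi$ has dimension $\delta+1$, and
$\Gamma_1\subset\Pi$ is a hypersurface of degree $m\leq2$. The map
$\tau|_\Delta$ is finite by Lemma~\ref{l:ample}, so $\tau(\Delta)=\Gamma_1$.
By Step~2 we can write
\[
\tau^*\Gamma_1=a\Delta+D
\]
on $W^\circ$, where $a\geq1$ and $D$ is an effective divisor not containing
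$\Delta$. Restricting to $\Delta$ and using \eqref{e:normal}, we get
\[
mL\equiv 2aL+D|_\Delta .
\]
Since $L$ is ample, this forces $m=2$, $a=1$ and $D\cap\Delta=\emptyset$. So
the equation of $\Gamma_1$ pulls back to an equation of the smooth divisor
$\Delta$. Its differential cannot vanish at any point of
$\tau(\Delta)=\Gamma_1$, and $\Gamma_1$ is a smooth quadric. It meets the
line $\langle u_0,u_1\rangle\subset\Pi$ in a scheme of length two, so it
contains $u_1$.
\qed

\section{Proof of the main theorem}

\npar{Proof of Theorem~\ref{t:main}.}
If $r=1$, then $d=n+1$ and $\cC_x=\PP(T_{X,x})$, and there is nothing to
prove. Let $r\geq2$. Statement (a) is given by Lemmas~\ref{l:irreducible} and
\ref{l:nondegenerate}. By Theorem~\ref{t:HK} and Proposition~\ref{p:contact},
\[
(r-1)\,\delta\leq k\delta\leq\gamma_k-\gamma_0\leq d-2 ,
\]
which is (b).

Suppose that equality holds and $r\geq3$. Then $k=r-1\geq2$, and
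$\gamma_j=j\delta$ for all $j\leq k$. By Proposition~\ref{p:contact} the
assumptions of Proposition~\ref{p:scorza} are satisfied. Hence $\cC_x$ is
$v_2(\PP^{r-1})$, $\PP^{r-1}\times\PP^{r-1}$, $G(2,2r)$, or the Cayley plane
with $r=3$. These are the VMRTs of the manifolds listed in (c), and
Theorem~\ref{t:Mok} gives the result.
\qed

\npar{Proof of Corollary~\ref{c:main}.}
Suppose that $r\geq3$, so that
\[
n\geq d_2+1=2d-1-\delta .
\]
If $\delta=0$, then $2n\geq4d-2\geq3d$, with equality only for $d=2$ and
$n=3$. If $\delta>0$, Theorem~\ref{t:main} gives
$2\delta\leq(r-1)\delta\leq d-2$, and again $2n\geq3d$. Equality now forces
$r=3$ and $2\delta=d-2$, so Theorem~\ref{t:main}(c) applies. This proves (a)
and (b).

Suppose that $r\geq4$. If $\delta=0$, then $n\geq d_2+2=2d$. If $\delta>0$,
then $k\geq3$ by Theorem~\ref{t:HK}. Proposition~\ref{p:contact} gives
$\gamma_2\leq p-\delta$. By Lemma~\ref{l:contact}(b),
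\[
n>\dim S_2\geq\dim S_1+\delta+1=2d-1 .
\]
This proves (c).
\qed

\begin{example}
The invariants of the manifolds in Theorem~\ref{t:main}(c) are as follows.
\[
\begin{array}{c|c|c|c|c}
X & n & d & \delta & \cC_x\\ \hline
LG(r,2r) & r(r+1)/2 & r+1 & 1 & v_2(\PP^{r-1})\\
G(r,2r) & r^2 & 2r & 2 & \PP^{r-1}\times\PP^{r-1}\\
OG(2r,4r) & r(2r-1) & 4r-2 & 4 & G(2,2r)\\
E_7/P_7\ \ (r=3) & 27 & 18 & 8 & \text{Cayley plane}
\end{array}
\]
In each case the determinant, the Pfaffian or the Cartan cubic on the big
cell defines a hyperplane section with a point of multiplicity $r$. By
\cite[Prop.2.6]{HK05} the length is at least $r$. So equality holds in
Theorem~\ref{t:main}(b). Since $rd=2n$, the cases $r=3$ and $r=4$ show that
both constants in Corollary~\ref{c:main} are optimal.
\end{example}

\begin{remark}
The assumption $\delta>0$ is needed in Theorem~\ref{t:main}(a): the VMRT of a
homogeneous contact manifold of Picard number one, other than the projective
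space, lies in the contact hyperplane. For $r=2$, equality in
Theorem~\ref{t:main}(b) means $d=n$, which is the case of the quadric. Our
argument does not cover this case, because the secant variety of $\cC_x$ then
fills the whole space. It is treated in \cite{DH17} when every rational curve
on $X$ has anticanonical degree at least $n$.
\end{remark}

\end{document}
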